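# Gravitational waves in place of matter, and a converse to the black hole area theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that compactly supported matter obeying the dominant energy condition, strictly at one point, can be replaced in an initial data set by gravitational waves, without changing the data outside the matter. No smallness or symmetry is assumed. We deduce a converse to Hawking's area theorem. In a smooth vacuum spacetime that starts without trapped surfaces, any finite collection of Kerr horizons can form and then be succeeded, in finite time, by any Kerr black hole whose area exceeds their total area. Extremal black holes are allowed at both stages.

## 1. Introduction

Christodoulou [1] and Klainerman–Rodnianski [2] showed that gravitational waves can form trapped surfaces. Yu [3] showed that a Maxwell field can play the role of the waves. Two questions lie behind these results. Can matter produce anything that gravitational waves cannot? And which black holes can be produced, either from regular data or from other black holes?

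### Previous results

Li–Yu [4] obtained trapped surface formation from Cauchy data, and Shen–Wan [5] obtained several trapped regions. Exact Kerr black holes were known to form in vacuum in two regimes.

* **Very slow rotation.** Li–Mei [6] and Kehle–Unger [7] treated $|a|\ll M$. Kehle and Unger, who had disproved the third law of black hole thermodynamics with charged matter [8], asked for the full range $|a|\le M$. They also asked for a mechanism that spins a Kerr black hole both up and down.
* **Extremal rotation.** Czimek [9] recently glued any Boyer–Lindquist sphere of a Kerr exterior to an extremal Kerr horizon of sufficiently large mass. This disproves the third law in vacuum, with data in $H^{7/2-}_{\rm loc}\times H^{5/2-}_{\rm loc}$. His method does not treat subextremal targets.

For the constraint equations, the gluing theorems of Corvino–Schoen and Chruściel–Delay [10] are perturbative. The obstruction-free gluing of Czimek–Rodnianski [11] and Mao–Oh–Tao [12] works near flat data. High-frequency waves are known to imitate matter in several settings; see Burnett and the survey of Huneau–Luk [13]. Touati [14] approximated null dust data by vacuum data. Wan [15] proved that metrics of nonnegative scalar curvature are locally uniform limits of scalar-flat metrics.

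### New results

All data are smooth and three-dimensional. For $(\Sigma,g,k)$ put
$$\Phi(g,k)=(\mu,J),\qquad 2\mu=R_g-|k|^2+(\operatorname{tr}k)^2,\qquad J=\operatorname{div}k-d\operatorname{tr}k .$$
The dominant energy condition (DEC) is $\mu\ge|J|$. It is *strict* where $\mu>|J|$.

A surface $S$ with outward mean curvature $H$ has expansions $\theta^\pm=H\pm\operatorname{tr}_Sk$. It is *untrapped* if both are positive. A *barrier* is a smooth function $F$ with finitely many critical points such that
$$\operatorname{tr}_\Pi\nabla^2F>|dF|\,|\operatorname{tr}_\Pi k|\quad\text{for every 2-plane }\Pi\subset\ker dF. \tag{1}$$
At regular points this says that the level sets are untrapped.

**Theorem A.** *Let $(\Sigma,g_0,k_0)$ satisfy the DEC, strictly at some point, and be vacuum outside a compact connected smooth domain $D$. Then there are smooth vacuum data $(g_n,k_n)$, equal to $(g_0,k_0)$ outside $D$, with $g_n\to g_0$ uniformly and $k_n\to k_0$ as distributions. They can be chosen so that a given barrier for $(g_0,k_0)$ remains a barrier.*

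In particular, a compactly supported Maxwell field that is not everywhere null can be replaced by gravitational waves with exactly the same exterior.

A Kerr black hole $\mathcal K$ with $M>0$ and $|a|\le M$ has horizon area
$$|\mathcal K|=8\pi M\big(M+\sqrt{M^2-a^2}\big).$$
Call a sphere a *$\mathcal K$-horizon* if an isometry of a spacetime neighbourhood takes it to a section of the future event horizon of $\mathcal K$. The *apparent horizon* of a slice is the boundary of the union of all compact smooth domains whose boundaries have $\theta^+\le0$.

**Theorem B.** *Let $m\ge0$, and let $\mathcal K_1,\dots,\mathcal K_m,\mathcal K_*$ be Kerr black holes, extremal or not, with*
$$|\mathcal K_1|+\dots+|\mathcal K_m|<|\mathcal K_*|. \tag{2}$$
*There are smooth, complete, asymptotically flat vacuum data on $\Sigma_0\cong\mathbb R^3$ whose maximal development has Cauchy hypersurfaces $\Sigma_1\subset J^+(\Sigma_0)$ and $\Sigma_2\subset J^+(\Sigma_1)$ with the following properties.*

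1. *$\Sigma_0$ contains no closed embedded trapped, marginally trapped or antitrapped surface, and its apparent horizon is empty.*
2. *The apparent horizon of $\Sigma_1$ is a disjoint union $S_1\cup\dots\cup S_m$, where $S_i$ is a $\mathcal K_i$-horizon. It minimizes area among the surfaces enclosing it.*
3. *The apparent horizon of $\Sigma_2$ is a $\mathcal K_*$-horizon lying on the event horizon. To the future of $\Sigma_2$, the domain of outer communication and a neighbourhood of the event horizon are exactly those of $\mathcal K_*$.*

Hawking's area theorem [16] gives the non-strict form of (2) for any such process. So the threshold is optimal, and apart from the equality case the area theorem is the only restriction. Four special cases are worth stating.

* Every Kerr black hole, $|a|\le M$, forms exactly from smooth data free of trapped surfaces.
* The third law fails in $C^\infty$, starting from any subextremal Kerr horizon, with arbitrarily small increase of area. Schwarzschild of mass $M$ can become extremal Kerr of any mass above $\sqrt2M$.
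* Extremal Kerr of mass $M$ can become Schwarzschild of any mass above Christodoulou's irreducible mass $M/\sqrt2$.
* Two Schwarzschild horizons of mass $M$ can be succeeded by one of any mass above Hawking's bound $\sqrt2M$.

**Scope.** Our gluing is spacelike. The slice $\Sigma_0$ has no trapped surfaces, but it does meet the event horizon. The slices in [7, 9] lie entirely outside the black hole. We do not recover that property, and we do not prove the characteristic gluing conjecture of [7]. The ADM mass of our spacetimes equals the final mass, so nothing is asserted about energy radiated to infinity.

Section 3 proves Theorem A. Sections 4–7 build the pieces needed for Theorem B, with matter allowed. Section 8 assembles them and removes the matter.

## 2. Foliated data

On $I\times S^2$ let $g=N^2ds^2+\gamma_s$ and $\nu=N^{-1}\partial_s$. Put
$$A=\frac{\partial_s\gamma}{2N},\quad H=\operatorname{tr}A,\quad \kappa=k(\nu,\nu),\quad \omega=k(\nu,\cdot)|_{TS^2},\quad B=k|_{TS^2}.$$
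The *data of a leaf* are $(\gamma,\omega,\theta^+,\theta^-)$. For a positive function $u$ on $S^2$ define
$$W^\pm(\gamma,\omega,u)=K_\gamma+\operatorname{div}\eta^\pm-|\eta^\pm|^2,\qquad \eta^\pm=\pm\omega-d\log u,$$
where $K_\gamma$ is the Gauss curvature. The formula $R_g=2K_\gamma-2\nu H-H^2-|A|^2-2\Delta N/N$ and the splitting of $\operatorname{div}k$ give
$$\mu\pm J(\nu)=-\nu\theta^\pm+W^\pm(\gamma,\omega,N)-\tfrac12|A\pm B|^2-\tfrac12\theta^+\theta^-\pm\kappa\theta^\pm, \tag{3}$$
$$NJ^\top=\partial_s\omega+NH\omega+\operatorname{div}(NB)-d(N\kappa)-N\,d\operatorname{tr}B. \tag{4}$$
The DEC is strict if both $\mu\pm J(\nu)$ exceed $|J^\top|$.

In a spacetime, with future unit normal $n$, the numbers $\pm\theta^\pm$ are the null expansions along $n\pm\nu$. So being untrapped does not depend on the slice. A boost that is constant on the sphere rescales $\theta^\pm$ and preserves $\omega$.

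**Lemma 1.** *Let $U$ be a compact smooth domain. Suppose $F|_U$ has a local maximum at a point where (1) holds. Then this point lies on $\partial U$, and $\partial U$ has $\theta^\pm>0$ there.*

*Proof.* Condition (1) excludes an interior maximum. At a boundary maximum, $\nabla F=c\nu$ with $c\ge0$. With $\Pi=T\partial U$,
$$0\ge\Delta_{\partial U}F=\operatorname{tr}_\Pi\nabla^2F-cH>c\,(|\operatorname{tr}_\Pi k|-H).\qquad\square$$

## 3. Proof of Theorem A

We add waves to an unknown background $(g,k)=(g_0,k_0)+w$, where $w=(h,\ell)$, and solve for $w$. The wave amplitudes will depend pointwise on $g$, so no derivatives are lost.

Write $w'=(h,\nabla h,\ell)$ and $w''=(\nabla^2h,\nabla\ell)$. Then
$$\Phi(g,k)=a(x,h)\,w''+b(x,w') \tag{5}$$
with smooth $a,b$. Fix $p=12$. We use Bessel potential spaces of sections on $\Sigma$ *supported in $D$*:
$$X=H^{3/2,p}_D\times H^{1/2,p}_D,\qquad Y=H^{-1/2,p}_D .$$
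We need four standard facts about them:

* $X\subset C^{1,1/4}\times C^{0,1/4}$.
* The inclusion $L^p_D\subset Y$ is compact.
* $C^{0,3/4}$ functions are bounded multipliers on $H^{-1/2,p}$.
* $C_c^\infty(\mathring D)$ is dense in $Y$.

Let $(\mu_0,J_0)=\Phi(g_0,k_0)$. Choose a ball $U\Subset\mathring D$ on whose closure the DEC is strict. Let $I_g$ be the positive $g_0$-symmetric automorphism of $T^*\Sigma$ with $|I_g\xi|_g=|\xi|_{g_0}$. For $z$ in a finite-dimensional space $Z$ of smooth sections supported in $U$, chosen below, put
$$T(g,z)=(\mu_0,I_gJ_0)+z,\qquad G(w,z)=\Phi(g,k)-T(g,z).$$
For small $(w,z)$, the pair $T(g,z)$ satisfies the DEC with respect to $g$. This use of $I_g$ follows the idea of the modified constraint operator of Corvino–Huang [17]. By (5), $G:X\times Z\to Y$ is smooth near $0$, and $G(0)=0$.

### Step 1. A right inverse

Let $P=D_wG(0)$. In any chart, with $\bar h^{ij}=h^{ij}-(\operatorname{tr}h)g_0^{ij}$ and likewise for $\ell$,
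$$Pw=\big(\tfrac12\partial_i\partial_j\bar h^{ij},\ \partial_j\bar\ell^{ij}\big)+\text{terms linear in }w' .$$
The map $h\mapsto\bar h$ is invertible.

As in [12], we use Bogovskiĭ operators. Let $\vartheta$ be a bump function of integral one supported in a ball. By Costabel–McIntosh [18, §3], there are pseudodifferential operators $\mathcal B^j$ of order $-1$ with $\partial_j\mathcal B^jf=f-\vartheta\int f$. They preserve support in any compact convex set containing that ball.

Given $f=(f^0,f^i)$, set
$$\bar h^{ij}=2\mathcal B^{(i}\mathcal B^{j)}f^0,\qquad Q^{ij}=\mathcal B^jf^i,\qquad V^{ijl}=\mathcal B^lQ^{[ij]},\qquad \bar\ell^{ij}=Q^{(ij)}+\partial_l(V^{ilj}+V^{jli}).$$
Modulo smoothing operators, $\frac12\partial_i\partial_j\bar h^{ij}=f^0$ and $\partial_j\bar\ell^{ij}=\partial_jQ^{(ij)}+\partial_lQ^{[il]}=f^i$.

Cover $D$ by finitely many coordinate balls that meet it in a ball or a half-ball. Apply these operators to the pieces of $f$ under a partition of unity. We obtain a pseudodifferential operator $S_0:Y\to X$ of orders $(-2,-1)$ such that $PS_0-1$ has order $-1$, and hence is compact on $Y$. So $PS_0Y$ is closed and has finite codimension.

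We claim that $PC_c^\infty(\mathring D)+C_c^\infty(U)$ is dense in $Y$. A functional annihilating it restricts to a distribution $(\mathsf N,\mathsf Y)$ on $\mathring D$ that vanishes on $U$ and solves $P^*(\mathsf N,\mathsf Y)=0$. After trace reversal, these equations express $\nabla_{(i}\mathsf Y_{j)}$ linearly in $\mathsf N$, and $\nabla^2\mathsf N$ linearly in $(\mathsf N,\nabla\mathsf N,\mathsf Y,\nabla\mathsf Y)$. The usual identity for $\nabla^2\mathsf Y$ in terms of $\nabla\nabla_{(i}\mathsf Y_{j)}$ and curvature then shows that this quadruple is parallel for a smooth connection. It therefore vanishes on the connected set $\mathring D$. By density the functional is zero, which proves the claim.

Hence we can choose $Z$, and a finite-dimensional space $V_0\subset C_c^\infty(\mathring D)$, so that
$$Y\times V_0\times Z\ni(f,v,z)\longmapsto P(S_0f+v)-z\in Y$$
is onto. This map is Fredholm. Thus $DG(0)$ has a bounded right inverse $\mathcal S$ whose values have the form $(S_0f+v,z)$.

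Fix a small closed ball $\mathcal U$ about $0$ in $X\times Z$.

### Step 2. Decomposition into waves

Let $\tau>0$. Let $\chi\in C_c^\infty(\mathring D;[0,1])$ vanish near the critical points of the barrier $F$. If no barrier is given, ignore all conditions involving $F$.

We construct finitely many functions $\phi_a$, and symmetric tensors $E_a$ depending smoothly on $(x,g(x),z)$, such that with $\xi_a=d\phi_a$,
$$\operatorname{tr}_gE_a=0,\qquad E_a(\xi_a^\sharp,\cdot)=0,\qquad E_a(\nabla F,\nabla F)=0, \tag{6}$$
$$\sum_a\tfrac12|E_a|^2|\xi_a|\,\big(|\xi_a|,\xi_a\big)=\chi^2T_\tau,\qquad T_\tau:=T(g,z)+(\tau,0). \tag{7}$$
All norms and gradients here refer to $g$.

The parameters $(x,g(x),z)$, with $x\in\operatorname{supp}\chi$, range over a compact set on which $T_\tau$ satisfies the strict DEC. Every interior point of the unit ball lies inside an inscribed tetrahedron. So at each parameter value, $T_\tau$ is a positive combination of four independent vectors $(1,\xi_a/|\xi_a|)$. After a small perturbation, no $\xi_a$ is parallel to $dF$.

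Extend the $\xi_a$ to differentials $d\phi_a$. For nearby parameters, $T_\tau=\sum c_a(1,\xi_a/|\xi_a|)$ with smooth $c_a>0$. Choose a $g$-orthonormal coframe $(e_1,e_2,\xi_a/|\xi_a|)$ with $e_1\perp dF$. With a finite partition $\sum\zeta^2=1$ of the parameter set, the tensors
$$E_a=\chi\zeta\sqrt{c_a}\,|\xi_a|^{-1}(e_1\otimes e_2+e_2\otimes e_1)$$
satisfy (6) and (7).

We are free to multiply the phases by positive constants. Do this so that the ranges of $|d\phi_a|_{g_0}$ on the respective supports are pairwise disjoint. Then $d(\phi_a\pm\phi_b)\ne0$ on the common support whenever $a\ne b$.

### Step 3. The oscillating data

Put
$$g_\lambda=g+\frac2\lambda\sum_aE_a\sin\lambda\phi_a,\qquad k_\lambda=k+\sum_a|\xi_a|E_a\cos\lambda\phi_a,\qquad G_\lambda(w,z)=\Phi(g_\lambda,k_\lambda).$$
We claim that
$$G_\lambda=\Phi(g,k)-\chi^2T_\tau+\sum_\psi c_\psi(x,w',z)e^{i\lambda\psi}+\lambda^{-1}(\alpha_\lambda w''+\beta_\lambda). \tag{8}$$
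Here the sum is finite, and $d\psi\neq0$ on the support of $c_\psi$. The coefficients $\alpha_\lambda$ and $\beta_\lambda$ are smooth functions of $(x,h,z)$ and $(x,w',z)$ respectively, of $1/\lambda$, and periodically of the $\lambda\phi_a$.

To prove (8), recall that in coordinates $\Phi$ is the sum of a term linear in $(\partial^2g,\partial k)$ and a term quadratic in $(\partial g,k)$, with coefficients depending on $g$. Expand in $\lambda$.

The terms of order $\lambda$ are linear in $\operatorname{tr}E_a$ and $E_a(\xi_a^\sharp,\cdot)$, so they vanish.

At order one we find $\Phi(g,k)$, terms with one trigonometric factor, and terms with two. New nonoscillating terms arise only when a wave interacts with itself. They contain neither $k$ nor derivatives of $g,E_a,\xi_a$. So they can be computed with $g$ Euclidean, $k=0$, $E$ constant and $\phi=s$ a Cartesian coordinate.

In that model $N=1$, $\kappa=\omega=0$ and $A=B=E\cos\lambda s$. The local formulas (3) and (4) give $\mu-J(\nu)=0$ and $J^\top=0$. They also show that $\mu+J(\nu)$ has mean $-|E|^2+O(\lambda^{-1})$. After rescaling the phase, the mean contribution is $-\frac12|E|^2|\xi|(|\xi|,\xi)$. Now (7) gives (8).

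Next we show that
$$\|G_\lambda-G\|_{C^1(\mathcal U;Y)}\ \text{can be made arbitrarily small.} \tag{9}$$
By (8), the difference has three parts.

* The part $(1-\chi^2)T-\chi^2(\tau,0)$ is small in $C^1(\mathcal U;L^p)$ if $\tau$ is small and $\chi=1$ outside a subset of $D$ of small measure. Fix such $\tau$ and $\chi$.
* The functions $c_\psi$, and their derivatives in unit directions of $X\times Z$, lie in a compact subset of $C^0$. By the Riemann–Lebesgue lemma, their products with $e^{i\lambda\psi}$ tend weakly to zero in $L^p$. Hence they tend to zero in $Y$, uniformly, as $\lambda\to\infty$.
* The coefficient $\lambda^{-1}\alpha_\lambda$ is $O(\lambda^{-1})$ in $C^0$ and $O(1)$ in $C^1$. So it is $O(\lambda^{-1/4})$ in $C^{0,3/4}$. Also $\lambda^{-1}\beta_\lambda$ is $O(\lambda^{-1})$ in $C^0$. The same bounds hold for derivatives in $(w,z)$.

This proves (9). Consequently, for each small $\epsilon$ we can choose $\tau,\chi$ so that, for all large $\lambda$, the map $y\mapsto y-G_\lambda(\mathcal Sy)$ is a contraction of the $\epsilon$-ball of $Y$. Its fixed point gives
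$$\Phi(g_\lambda,k_\lambda)=0,\qquad w=S_0f+v,\qquad \|w\|_X\le C\epsilon .$$
The data are unchanged outside $D$. Letting $\epsilon\to0$, with $\lambda$ sufficiently large, gives the asserted convergence.

### Step 4. Smoothness

Let $\mathcal Qf=(S_0f)''$, a pseudodifferential operator of order zero. On all of $\Sigma$ the equation reads
$$f+\tilde a\,\mathcal Qf=\mathcal Ef+\tilde b(x,w'). \tag{10}$$
Here $\mathcal E$ has order $-1$, $\tilde b$ is smooth, and $\tilde a=a(x,h)-a(x,0)+\lambda^{-1}\alpha_\lambda$ is small in $C^{0,3/4}$. So $1+\tilde a\mathcal Q$ is inverted by the same Neumann series on $H^{-1/2,p}$ and on $L^p$. The right side of (10) lies in $L^p$, and hence $f\in L^p$.

Suppose $f\in W^{l,p}$. Then $w'\in W^{l+1,p}$, so $\tilde a\in C^{l+1}$ and the right side of (10) lies in $W^{l+1,p}$. Apply to (10) $l$ Lie derivatives and one difference quotient along the flow of a vector field. The iterated commutators with $\tilde a\mathcal Q$ are uniformly bounded on $L^p$. Inverting $1+\tilde a\mathcal Q$ on $L^p$ gives $f\in W^{l+1,p}$. By induction the data are smooth on $\Sigma$, including across $\partial D$.

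### Step 5. The barrier

The planes $\Pi\subset\ker dF$ over $D$ form a compact set. So for small $\epsilon$, condition (1) holds for $(g,k)$ with a uniform margin.

On $\operatorname{supp}\chi$ let $\nu=\nabla F/|\nabla F|$ and $\Pi=\nu^\perp$. By (6),
$$\operatorname{tr}_\Pi E_a=0,\qquad E_a(\xi_a^\Pi,\nu)=0,$$
where $\xi_a^\Pi$ is the projection of $\xi_a^\sharp$ to $\Pi$. Up to $O(\lambda^{-1})$, each wave changes the Christoffel symbols by $(\xi_iE_j^l+\xi_jE_i^l-\xi^lE_{ij})\cos\lambda\phi$. Tracing over $\Pi$ and pairing with $\nu$ gives a multiple of
$$2E(\xi^\Pi,\nu)-\xi(\nu)\operatorname{tr}_\Pi E=0.$$
So the waves change both sides of (1) by only $O(\lambda^{-1})$. This proves Theorem A. $\square$

## 4. Collars

Call a pair $(\gamma,\omega)$ on $S^2$ *stable* if some $u>0$ makes both $W^\pm(\gamma,\omega,u)$ positive. This condition is open, and invariant under constant rescaling of $\gamma$. If $\omega=0$, it says that the first eigenvalue of $-\Delta+K_\gamma$ is positive.

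### Kerr spheres

Write $\Delta_r=r^2-2Mr+a^2$, with larger root $r_+$, and $\varrho^2=r^2+a^2\cos^2\vartheta$. The Boyer–Lindquist spheres are the spheres $S_{v,r}$ of ingoing Kerr coordinates, which extend smoothly across $r=r_+$.

On a Boyer–Lindquist slice we have $N=\varrho/\sqrt{\Delta_r}$ and $\kappa=\operatorname{tr}B=0$, and $\omega$ is an axisymmetric multiple of $d\phi$. Moreover
$$\theta^\pm=\frac{\sqrt{\Delta_r}}{\varrho}\,\mathsf h,\qquad \mathsf h=\tfrac12\partial_r\log\big[(r^2+a^2)^2-\Delta_ra^2\sin^2\vartheta\big]>0\quad(r\ge r_+).$$
So all spheres with $r>r_+$ are untrapped. For axisymmetric $u$ the form of $\omega$ gives
$$W^+=W^-=K_\gamma-\Delta u/u-|\omega|^2. \tag{11}$$

The null normals $L=\sqrt{\Delta_r}(n+\nu)$ and $\underline L=(n-\nu)/\sqrt{\Delta_r}$ are normalized by $\underline Lr=-1/\varrho$ and $\langle L,\underline L\rangle=-2$. They therefore extend smoothly to the future horizon. So do $\omega$ and $(A-B)/\sqrt{\Delta_r}$. We call the value $(\gamma_H,\omega_H)$ at $r=r_+$ the *horizon pair*.

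Equation (3) with the lower sign gives
$$\varrho^2\,W^\pm(\gamma,\omega,\varrho)=(r-M)\mathsf h+O(\Delta_r). \tag{12}$$
This has three consequences.

* A subextremal horizon pair is stable.
* In all cases, the spheres with $r$ slightly greater than $r_+$ are stable. In the extremal case this uses $\Delta_r=(r-M)^2$.
* An extremal horizon pair has $W^\pm(\gamma_H,\omega_H,\varrho)=0$. Also $\omega_H\not\equiv0$, because $\int\omega_H(\partial_\phi)\,dA=\pm8\pi aM$.

The next proposition builds on the collars of Mantoulidis–Schoen [19]; see [20] for other collars with $k\ne0$. The essential point is that it reaches the degenerate extremal pair.

**Proposition 2.** *Let $(\gamma_0,\omega_0)$ be stable. Let $(\gamma_1,\omega_1)$ have larger area, and be either stable or an extremal horizon pair. Then there are data on a compact cylinder $I\times S^2$, satisfying the strict DEC, whose inner and outer leaves carry these pairs up to diffeomorphism. The leaves are untrapped, and $\sup\theta^\pm$ can be made arbitrarily small.*

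*Proof.* Let $e^{x_*}$ be the ratio of the two areas. We first construct a smooth path $(\gamma(x),\omega(x),u(x))$, $0\le x\le x_*$, running inward from $(\gamma_1,\omega_1)$ to $(\gamma_0,\omega_0)$. Put
$$w=u^2\min W^\pm,\qquad j=u\,|\omega-\partial_x\omega|.$$
The path will satisfy $dA_{\gamma(x)}=e^{-x}dA_{\gamma_1}$, and $w>0$ for $x>0$. For some $c>0$ it will also satisfy
$$w\ge\big(\tfrac38j^2+c\big)x\quad\text{for small }x. \tag{13}$$

*The start of the path.* In the stable case take $(e^{-x}\gamma_1,\omega_1,u_1)$, where $u_1$ witnesses stability. Then (13) is immediate.

In the extremal case let $u_1=\varrho$ and $\beta=u_1|\omega_1|$. Let $\overline{\beta^2}>0$ be the mean of $\beta^2$. Take an axisymmetric solution $\psi$ of
$$-\operatorname{div}(u_1^2\nabla\psi)=\tfrac12\big(\overline{\beta^2}-\beta^2\big),$$
and set
$$\gamma(x)=e^{-x}\gamma_1,\qquad\omega(x)=e^{-x}\omega_1,\qquad u(x)=e^{x\psi}u_1 .$$
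By (11) and (12), $K_{\gamma_1}-\Delta u_1/u_1=|\omega_1|^2$. Hence
$$w=x\big[2\beta^2-\operatorname{div}(u_1^2\nabla\psi)\big]+O(x^2)=x\big[\tfrac32\beta^2+\tfrac12\overline{\beta^2}\big]+O(x^2).$$
Since $j=2\beta+O(x)$, this gives (13).

*The rest of the path.* By uniformization we may assume that $\gamma_0$ is conformal to $\gamma_1$. For $\gamma=e^{2\sigma}\gamma_1$,
$$e^{2\sigma}W^\pm=K_{\gamma_1}-\Delta_{\gamma_1}\sigma+\operatorname{div}_{\gamma_1}\eta^\pm-|\eta^\pm|^2_{\gamma_1}.$$
This is concave in $(\sigma,\omega,\log u)$. So, starting at a small $x>0$, we can interpolate convexly to a triple for $(\gamma_0,\omega_0)$ while keeping $W^\pm>0$.

Rescale the metrics so that their total area is proportional to $e^{-x}$. By Moser's argument, pulling back by a family of diffeomorphisms makes the area form $e^{-x}dA_{\gamma_1}$. Neither operation changes the start of the path.

*The collar.* For a positive function $p(x)$ take
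$$s=-x,\qquad N=u/p,\qquad \kappa=0,\qquad B=0 .$$
Then $\theta^\pm=H=p/u$. By (3) and (4),
$$u^2\big(\mu\pm J(\nu)\big)\ge pp'+w-Cp^2,\qquad u^2|J^\top|=pj,$$
where $C$ depends only on the path. It remains to arrange
$$pp'+w-Cp^2>pj. \tag{14}$$

Fix $x_0>0$ such that $24Cx_0\le1$ and (13) holds on $[0,x_0]$. Take
$$p=\delta(x+\tau)^{3/4},\qquad 0<\tau\le x_0.$$
On $[x_0,x_*]$ the function $w$ has a positive lower bound. So (14) holds there for all small $\delta$, uniformly in $\tau$. Fix such a $\delta$.

On $[0,x_0]$ we have
$$pp'-Cp^2\ge\frac{2p^2}{3(x+\tau)},\qquad pj\le\frac{2p^2}{3(x+\tau)}+\frac38j^2(x+\tau).$$
By (13), inequality (14) holds when $x>C_1\tau$, where $C_1=3\max j^2/(8c)$. When $x\le C_1\tau$, it holds as soon as $\frac23\delta(x+\tau)^{-1/4}>\max j$. That is true for small $\tau$. Finally, $\theta^\pm=O(\delta)$. $\square$

## 5. Joining pieces

We need a pointwise version of corner smoothing; compare Miao [21].

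**Lemma 3.** *Let data on $\{s\le0\}$ and $\{s\ge0\}$ have untrapped leaves and satisfy the strict DEC near $s=0$. Suppose $\gamma$ and $\omega$ agree at $s=0$, while both $\theta^\pm$ jump strictly downward. Then the data can be smoothed near $s=0$, keeping the strict DEC and untrapped leaves.*

*Proof.* Extend both sets of data smoothly past $s=0$. Let $\zeta$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$, with $\zeta'>0$ in between. Interpolate $N,\kappa,\omega,A,B$ linearly with weight $\zeta(s/\epsilon)$.

Define $\gamma$ by integrating $\partial_s\gamma=2NA$ from $s=-\epsilon$. For $s\ge\epsilon$ it differs from the original metric by an $s$-independent tensor that is $O(\epsilon)$ in every $C^l$. Remove this with a fixed cutoff, which preserves the strict inequalities.

For $|s|\le\epsilon$, the expansions are convex combinations of the one-sided values, up to $O(\epsilon)$. So they are positive. Let $d^\pm>0$ be the sizes of their jumps. By (3) and (4),
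$$\big(\mu+J(\nu),\,\mu-J(\nu),\,J^\top\big)=\frac{\zeta'}{\epsilon N}\big[(d^+,d^-,0)+O(\epsilon)\big]+\Psi(\zeta)+O(\epsilon).$$
Here $\Psi$ is continuous on $[0,1]\times S^2$ and takes the one-sided values at $\zeta=0,1$.

The bracket lies in the interior of the convex DEC cone. So does $\Psi(\zeta)$ when $\zeta$ is near $0$ or $1$. Elsewhere $\zeta'$ is bounded below, and the first term dominates as $\epsilon\to0$. $\square$

A *piece* is a DEC data set with a barrier, whose boundary components are regular level spheres of the barrier. Near each boundary sphere we require that it be either vacuum or strictly DEC. "Outward" means the direction in which the barrier increases.

**Proposition 4.** *Let $\mathcal P$ be a piece with a stable outer boundary sphere. Let $\mathcal P_n$ be pieces with an inner boundary sphere whose data converge smoothly to $(\gamma_1,\omega_1,0,0)$. Suppose $(\gamma_1,\omega_1)$ is stable or an extremal horizon pair, and has larger area than that boundary sphere of $\mathcal P$. Then, for large $n$, these spheres can be joined smoothly by a cylinder with untrapped leaves that satisfies the strict DEC in its interior.*

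*Proof.* First we prolong each piece slightly past the boundary sphere, with the strict DEC on the added part. In the strict case, any short smooth extension works.

In the vacuum case, take any smooth extension past the boundary $s=0$. Then $(\mu,J)$ vanishes to infinite order there. Choose a smooth function $f(s)$, zero on the original piece, such that on the added part $f''$ is positive, nondecreasing in $|s|$, and at least $\Lambda(|\mu|+|J|)$. To obtain $f''$, average $\Lambda\sup_{|s'|\le t|s|}(|\mu|+|J|)$ against a bump function in $t\in[1,2]$, and add $e^{-1/|s|}$.

Replace $\gamma$ by $e^{-f}\gamma$. Since $|f|+|f'|=O(|s|f'')$, formulas (3) and (4) show that $\mu\pm J(\nu)$ change by $f''(N^{-2}+O(|s|))$, while $J^\top$ changes by $O(|s|f'')$. For large $\Lambda$ and small $|s|\neq0$, the DEC is strict.

These prolongations change the boundary data as little as we wish. Take the collar of Proposition 2 from the prolonged $\mathcal P$ to $(\gamma_1,\omega_1)$, with expansions smaller than those of the boundary of the prolonged $\mathcal P$.

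For large $n$, a small cutoff perturbation of this collar matches $(\gamma,\omega)$ on the prolonged $\mathcal P_n$. The expansions jump downward there too, since those of $\mathcal P_n$ tend to zero. Apply Lemma 3 at both corners, away from the original pieces. $\square$

Condition (1) is preserved when $F$ is composed with a function of positive derivative. So the barriers of the pieces and the foliation of the cylinder combine to a single barrier.

## 6. Merging at arbitrarily small cost in area

**Proposition 5.** *Let $a_1,a_2,\eta>0$. On a ball with two balls removed there is a sequence of pieces with $k=0$ and $R>0$ with the following properties. The outer boundary is stable and has area less than $a_1+a_2+\eta$. The data of the two inner boundaries converge to $(\gamma_i,0,0,0)$, where $(\gamma_i,0)$ is stable and has area $a_i$.*

*Proof.* We join two long thin spheres end to end.

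*The model.* Choose a smooth odd function $f(\rho)$, concave for $\rho\ge0$ and constant for $\rho\ge\frac12$, with $f'(0)=1$ and $f'''(0)<0$. Since $f\le\frac12$, we have $I:=-\int_0^{1/2}f''/f\ge2$. Define an even function $q$ by
$$q''=-\frac{f''}{If},\qquad q(0)=q'(0)=0 .$$
Then $q'=1$ for $\rho\ge\frac12$. The metric
$$g=e^{2q}(d\rho^2+dz^2)+f^2d\phi^2,\qquad \rho\ge0,\quad |z|\le\pi/2,$$
is smooth at the axis. Its scalar curvature $R=-2e^{-2q}(q''+f''/f)$ is nonnegative, and positive on the axis.

The function $\ell=q'+f'/f$ satisfies $\ell'=q''+f''/f-(f'/f)^2\le0$, and it decreases from $\infty$ to $1$. Define a smooth even function $b$ by $b(0)=0$ and $b'(\rho)=1/\ell(2\rho)$. Then
$$b''\ge0,\qquad b'\le1,\qquad \ell b'\ge1,\qquad b''(0)=2 .$$

Let $F=e^b\cos z$. Its only critical point is the origin, where the Hessian has eigenvalues $2,2,-1$. So (1) holds there. With $t=\tan z$, the mean curvature of the level sets satisfies
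$$e^q(b'^2+t^2)^{3/2}H=b'^2(\ell b'-1)+t^2\big(b''+\ell b'-b'^2\big)\ge0 .$$
The zero level consists of the two totally geodesic surfaces $z=\pm\pi/2$.

*Capping.* For $\rho\ge\frac12$ put $y_1+iy_2=e^{q+iz}$. There $g=dy_1^2+dy_2^2+f^2d\phi^2$ is flat, and $F$ is a constant multiple of $y_1$.

Fix $c>e^{b(1/2)}$. The level $\{F=c\}$ is a flat cylinder. The region $\{0\le F\le c\}$ has two ends, $y_2\to\pm\infty$, and each is the product of a $y_1$-interval with a flat half-cylinder.

Cut these half-cylinders at lengths $L_1$ and $L_2$. Close each with a disc of nonnegative curvature that is cylindrical near its boundary, keeping the product structure and the function $F$. We still have $R\ge0$ and $H\ge0$. The result is a cobordism from two spheres to one, with a single critical point of index one. It is therefore a ball with two balls removed.

The outer sphere has $K\ge0$, so it is stable. On the inner spheres $H=0$ and $\nu H\ge0$. So (3) gives $-\Delta N+KN\ge\frac12RN$ there, where $N=|dF|^{-1}$. The right side is nonnegative and not identically zero. Pairing with the first eigenfunction of $-\Delta+K$ proves stability.

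The outer area differs from the sum of the inner areas by a constant independent of $L_1,L_2$. Take $L_1,L_2$ large, with the inner areas in the ratio $a_1:a_2$, and rescale. This gives the required areas.

*Strictness.* Replace $g$ by $\psi^4g$, where $\psi=1-\epsilon e^{-\Lambda F}$. For large $\Lambda$,
$$\Delta\psi=\epsilon\Lambda e^{-\Lambda F}\big(\Delta F-\Lambda|dF|^2\big)<0$$
outside a neighbourhood of the origin on which $R$ is already positive. Also $\nu\psi>0$ at regular points of $F$. So for small $\epsilon>0$ the new metric has $R>0$, and $F$ is a barrier. Let $\epsilon\to0$. $\square$

## 7. Untrapped vacuum data that develop a Kerr horizon

We use Luk's theorem [22], with time reversed. Smooth data satisfying the null constraints on two null hypersurfaces that meet in a sphere determine a unique smooth vacuum solution in a double null slab along any compact portion of one of them. The width of the slab and the bounds on the solution depend only on bounds for the data. By compactness and uniqueness, the solution depends continuously on the data. The idea of solving backwards from a horizon is taken from [7, 8].

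We also use an elementary *bending* operation on spacelike hypersurfaces swept out by untrapped spheres. In a tubular neighbourhood of a leaf, write the leaves as graphs $y(s,\cdot):S^2\to\mathbb R^2$. They move in an outward spacelike direction exactly when $\partial_sy$ lies in an open convex cone, which depends continuously on $y$ and its angular derivatives.

We may therefore interpolate $\partial_sy$ convexly on an interval of length $\epsilon$, and remove the resulting displacement with a fixed cutoff. The leaves move by $O(\epsilon)$ in every $C^l$, so they stay untrapped. In this way we can round off a corner along a leaf, or prescribe the outward unit spacelike normal $\nu$ at a boundary leaf.

**Proposition 6.** *Let $\mathcal K$ be a Kerr black hole and let $r_1>r_+$. There are vacuum data sets $\mathcal V_n\cong[0,\infty)\times S^2$, foliated by untrapped spheres, with the following properties.*

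1. *The inner boundary data converge smoothly to $(\gamma_H,\omega_H,0,0)$.*
2. *$\mathcal V_n$ ends with a neighbourhood of $\{r\ge r_1\}$ in a Boyer–Lindquist slice.*
3. *A compact part of the interior of $\mathcal V_n\setminus\{r\ge r_1\}$ can be pushed to the future, within the development of that interior, to give a spacelike hypersurface $\mathcal V_n'$ containing a $\mathcal K$-horizon $S$. Outside $S$, the hypersurface $\mathcal V_n'$ is foliated by Kerr spheres $S_{v,r}$ with $r>r_+$.*
4. *To the future of $\mathcal V_n'$, the development of $\mathcal V_n$ contains the whole Kerr region $\{r\ge r_+\}$ and a neighbourhood of its horizon.*

*Proof.* *Perturbing the horizon.* Let $C$ be the horizon segment $-4\le v\le1$, and let $\underline C$ be the ingoing null hypersurface through $S_{1,r_+}$. Keep the Kerr data on $\underline C$.

On $C$, make a small change of the conformal metric, supported in $-2\le v\le-1$, so that the shear $\hat\chi$ is nonzero somewhere on every generator. Finitely many bumps with disjoint $v$-supports achieve this. Solve the null constraints backwards from $S_{1,r_+}$.

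Luk's theorem gives a thin vacuum slab on the exterior side of $C$. Transfer the function $v$ to it using double null coordinates. By uniqueness the slab is Kerr for $v\ge-\frac12$, and we attach the Kerr exterior there.

Along affinely parametrized generators, Raychaudhuri's equation reads $\theta'=-\frac12\theta^2-|\hat\chi|^2$. So the sphere $S_{\rm in}=C\cap\{v=-3\}$ has $\theta^+>0$. If the perturbation is small, all sections $v=\text{const}$ of $C$ have $\theta^->0$, as they do in Kerr.

*The hypersurface.* For small $x\ge0$, let $C_x$ be the outgoing null hypersurface through $S_{0,r_++x}$. These hypersurfaces foliate a one-sided neighbourhood of $C\cap\{-3\le v\le0\}$, so they define an optical function $x$. For $x>0$ the sphere $S_{0,r_++x}$ is untrapped. Raychaudhuri's equation then gives $\theta^+>0$ on $C_x\cap\{v\le0\}$.

Since $\langle dx,dx\rangle=0$ and $\langle dx,dv\rangle>0$, the hypersurface
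$$x=\epsilon(v+3)/3,\qquad -3\le v\le0,$$
is spacelike for small $\epsilon>0$. Its leaves $v=\text{const}$ are untrapped. It runs from $S_{\rm in}$ to $S_{0,r_++\epsilon}$. Continue it by the Boyer–Lindquist slice through the latter sphere, and round off the corner.

*Crossing the horizon.* Now pose the same perturbation on an outgoing null hypersurface $C^\sigma$ of Kerr lying slightly inside the horizon, with $C^\sigma\to C$ as $\sigma\to0$. The resulting slabs have uniform width and converge to the slab above.

For small $\sigma$, the new slab therefore contains in its interior the backward continuation $\mathcal H$ of the Kerr horizon. The metric is Kerr on both sides of $\mathcal H$ for $v\ge0$. Being spacelike and having untrapped leaves are open conditions. So our hypersurface persists with the same Boyer–Lindquist end, and it now starts on $C^\sigma$ and crosses $\mathcal H$.

Bend it at the inner boundary so that $(n+\nu,n-\nu)=(cL,c^{-1}\underline L)$ for a constant $c>0$. Here $(L,\underline L)$ is a normalized null frame that tends to the Kerr frame with the perturbation. Take $c$ large, and then take the perturbation and $\sigma$ small depending on $c$. This defines $\mathcal V_n$ and gives 1 and 2.

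Consider the closed region between $\mathcal V_n$ and $\mathcal H$, on the exterior side of $\mathcal H$. A past-directed causal curve cannot leave it through $\mathcal H$. In the Kerr part, such a curve reaches either the Boyer–Lindquist slice or the compact slab. The slab has a time function, so the curve must leave through $\mathcal V_n$. Thus the region lies in the domain of dependence of the interior of $\mathcal V_n$, which is an open set.

*The later slice.* In Kerr, the graph $v=f(r)$ is spacelike when
$$a^2\sin^2\vartheta-2(r^2+a^2)f'+\Delta_rf'^2<0.$$
This holds for $1\le f'\le(r^2+a^2)/\Delta_r$, by checking the endpoints and using convexity. The upper value is the slope of the Boyer–Lindquist slice.

Fix $r_2\in(r_+,r_1)$. Going inward, lower the slope to $1$ near $r_2$. On the Boyer–Lindquist slice, $f(r_2)\to\infty$ as $\epsilon\to0$. So if $\epsilon$ was chosen small, the new graph meets the horizon at a sphere $S=S_{v_1,r_+}$ with $v_1>0$.

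Continue inward by $x=\tau(v-v_1)$, with $\tau>0$ small, until this hypersurface meets $\mathcal V_n$ just inside $\mathcal H$. Round off the corners on the inner side of $S$. This gives $\mathcal V_n'$, and properties 3 and 4 follow. $\square$

## 8. Proof of Theorem B

**Assembly.** For each $i$, choose $r_i$ slightly larger than the horizon radius of $\mathcal K_i$. By (12), the sphere $r=r_i$ is stable, and its area is as close to $|\mathcal K_i|$ as we wish.

Apply Proposition 6 to $\mathcal K_i$ and truncate the data at $r=r_i$. Call the result a *block*. Take a Euclidean ball with $k=0$, barrier $|x|^2$, and boundary area less than $|\mathcal K_i|$. By Proposition 4, we can join it to the inner boundary of such a block. This gives $m$ pieces, each a ball with stable boundary.

Propositions 4 and 5 join any two balls with stable boundary into one such ball. Its boundary area exceeds the sum of the two areas by as little as we wish. After $m-1$ steps, (2) leaves us with a single ball whose boundary is stable and has area less than $|\mathcal K_*|$. If $m=0$, take a small Euclidean ball instead.

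By Proposition 4, join this ball to an untruncated block $\mathcal V_n$ for $\mathcal K_*$. We obtain smooth DEC data on $\mathbb R^3$ with a barrier $F$.

**Removing the matter.** The closure of each component of the complement of the blocks is a compact connected smooth domain. The DEC is strict somewhere in it, and the data are vacuum just outside it. Apply Theorem A in a neighbourhood of each of these domains.

The result is a smooth vacuum data set $\Sigma_0$. The blocks are unchanged, and $F$ is still a barrier. The data are exactly Kerr outside a compact set, so they are complete and asymptotically flat.

**Property 1.** Every connected closed embedded surface in $\mathbb R^3$ bounds a compact domain. By Lemma 1, the boundary of every compact smooth domain has a point where $\theta^\pm>0$. This proves property 1.

**Property 2.** The developments of the interiors of the blocks embed disjointly in the maximal development of $\Sigma_0$. Define $\Sigma_1$ by making the deformation of Proposition 6(3) in the blocks for $\mathcal K_1,\dots,\mathcal K_m$. It is a compactly supported spacelike deformation of $\Sigma_0$, hence a Cauchy hypersurface. It contains $\mathcal K_i$-horizons $S_i$, which bound disjoint balls and have $\theta^+=0$. If $m=0$, then $\Sigma_1=\Sigma_0$ and there is nothing more to prove here.

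Let $\Omega\subset\Sigma_1$ be the open exterior of these balls. On its deformed parts, replace $F$ by increasing functions of $r$ that take a common minimum value on the $S_i$. This gives a barrier on $\Omega$ whose minimum over $\overline\Omega$ is attained exactly on $\partial\Omega$.

Suppose a compact smooth domain $U$ meets $\Omega$. Then the maximum of $F$ on $U\cap\overline\Omega$ is attained in $\Omega$. By Lemma 1, $\partial U$ has $\theta^+>0$ somewhere. Hence the apparent horizon is exactly $\bigcup S_i$.

The unit field $\nabla F/|\nabla F|$ has positive divergence in $\Omega$ away from finitely many points, and it is the outward normal on $\bigcup S_i$. By the divergence theorem, every enclosing surface has area at least $\sum|S_i|$. This proves property 2.

**Property 3.** Define $\Sigma_2$ by also deforming the block for $\mathcal K_*$. The same argument shows that its apparent horizon is a $\mathcal K_*$-horizon.

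By Proposition 6(4), the future of $\Sigma_2$ contains the Kerr region $\{r>r_+\}$, with its complete future null infinity, together with a neighbourhood of its horizon. A past-directed causal curve from this region stays in it until it meets $\Sigma_2$. So, to the future of $\Sigma_2$, this region is the domain of outer communication and $\{r=r_+\}$ is the event horizon. $\square$
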